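\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\newcommand{\R}{\mathbb R}\newcommand{\T}{\mathbb T}\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}\newcommand{\PP}{\mathbb P}
\newcommand{\e}{\varepsilon}\newcommand{\p}{\partial}\newcommand{\na}{\nabla}
\newcommand{\om}{\omega}\newcommand{\wt}{\widetilde}
\newcommand{\cS}{\mathcal S}\newcommand{\cN}{\mathcal N}\newcommand{\cX}{\mathcal X}
\newcommand{\cA}{\mathcal A}\newcommand{\cJ}{\mathcal J}\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}\newcommand{\cD}{\mathcal D}
\newcommand{\sS}{\mathscr S}
\DeclareMathOperator{\dive}{div}\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
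\title[Failure of the hydrostatic approximation]
{Failure of the hydrostatic approximation of the Navier--Stokes system with smooth data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the three-dimensional Navier--Stokes equations with viscosity $\e^2$
between two no-slip walls at distance $\e$. We show that the hydrostatic
approximation is false for data which converge in $C^\infty$. Every nonzero
parallel flow, however small, is a limit of data whose solutions converge weakly
to a field that solves the hydrostatic system on no time interval. If the flow
has zero flux, the data can be chosen so that the solutions converge strongly to
zero at every positive time. In two dimensions with stress-free walls, the
approximation fails on a fixed time interval for small data which converge in
every non-analytic Gevrey class.
\end{abstract}
\maketitle

\section{Introduction}

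Let $\T=\R/2\pi\Z$. A viscous fluid in the layer $\T^2\times(0,\e)$, with
viscosity $\e^2$ and no external force, obeys
\[
(NS)\qquad \p_tU+U\cdot\na U-\e^2\Delta U+\na P=0,\qquad \dive U=0.
\]
Stretch the vertical variable to $y\in(0,1)$ and write $U=(u^\e,\e w^\e)$, where
$u^\e\in\R^2$ is the horizontal velocity. This gives
\begin{equation}\label{ANS}
\left\{\begin{aligned}
&\p_tu^\e+u^\e\cdot\na_xu^\e+w^\e\p_yu^\e-\e^2\Delta_xu^\e-\p_y^2u^\e+\na_xp^\e=0,\\
&\e^2\bigl(\p_tw^\e+u^\e\cdot\na_xw^\e+w^\e\p_yw^\e-\e^2\Delta_xw^\e-\p_y^2w^\e\bigr)+\p_yp^\e=0,\\
&\dive_xu^\e+\p_yw^\e=0,
\end{aligned}\right.
\end{equation}
which we supplement with the no-slip condition
\begin{equation}\label{BC}
(u^\e,w^\e)|_{y=0}=(u^\e,w^\e)|_{y=1}=0.
\end{equation}
The formal limit is the hydrostatic Navier--Stokes system, also known as the
primitive equations with vertical viscosity:
\begin{equation}\label{HNS}
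\p_tu+u\cdot\na_xu+w\p_yu-\p_y^2u+\na_xp=0,\qquad \p_yp=0,\qquad \dive_xu+\p_yw=0.
\end{equation}

If a horizontal viscosity of order one is kept, the analogous limit is well
understood \cite{AG,LT,FGK}. For \eqref{ANS} itself, the convergence theorems
need much more than smoothness. In two dimensions, Paicu, Zhang and Zhang
\cite{PZZ} justified the limit globally in time for small analytic data. For
convex data, G\'erard-Varet, Masmoudi and Vicol \cite{GMV} solved \eqref{HNS} in
a Gevrey class, and the limit was justified in Gevrey $9/8$ by Wang, Wang and
Zhang \cite{WWZ} and in Gevrey $3/2$ by Wang and Wang \cite{WW}. Paicu and Zhang
\cite{PZ} showed that small Gevrey $2$ data suffice, without convexity, once
$(NS)$ is replaced by its hyperbolic relaxation. Li and Yang \cite{LY} treated
the three-dimensional hyperbolic system.

On the other hand, \eqref{HNS} is linearly ill-posed near certain shear flows
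\cite{Re}; see \cite{HN} for the nonlinear inviscid problem. Without viscosity,
Grenier \cite{G99} and Bianchini, Coti Zelati and Ertzbischoff \cite{BCE}
constructed solutions which move away from the hydrostatic one at times
$T_\e\to0$. The instability theorems \cite{G00,GN,BG} for Prandtl layers also
concern vanishing times. Such results rule out convergence that is uniform in
time. They do not say whether the solutions converge at a fixed positive time,
or in $L^2_{t,x,y}$, or whether their weak limits solve \eqref{HNS}.

The purpose of this paper is to answer these three questions negatively for the
viscous system. Fix $\Theta\in C^\infty([0,1])$ with $\Theta(0)=\Theta(1)=0$ and put
\[
u_0=(0,\Theta(y)),\qquad w_0=0.
\]
The hydrostatic solution is then $u=(0,e^{t\p_y^2}\Theta)$, $w=0$, where
$e^{t\p_y^2}$ is the Dirichlet heat semigroup. Consider a sequence $\e\to0$ and
smooth divergence-free data $(u_0^\e,w_0^\e)$ which vanish on the walls and do
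not depend on $x_2$. We call them \emph{admissible} if
\begin{equation}\label{adm}
\|(u_0^\e-u_0,w_0^\e)\|_{C^m}=O(\e^{1-\delta})\qquad\text{for all }m\in\N,\ \delta>0.
\end{equation}
Since these data do not depend on $x_2$, the system \eqref{ANS}--\eqref{BC} has a
global strong solution, which is the only Leray solution.

Let $\cS=\T\times(0,1)$. For $b\in L^2_\sigma(\cS)$, let $\cN(b)$ be the solution
with datum $b$ of the planar Navier--Stokes equations in $\cS$, with unit
viscosity and no-slip condition. For $v=\cN(b)$, let $\theta[v]$ solve
\begin{equation}\label{scalar}
\p_t\theta+v\cdot\na\theta=\Delta\theta,\qquad \theta|_{\p\cS}=0,\qquad \theta|_{t=0}=\Theta(y).
\end{equation}
A bar denotes the horizontal average.

Our first result says that an arbitrary system of rolls of width $O(\e)$ can
emerge from admissible data.

\begin{thm}\label{T1}
Let $v_0\in L^2_\sigma(\cS)$, $v=\cN(v_0)$ and $\theta=\theta[v]$. There are
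admissible data whose solutions satisfy
\begin{equation}\label{T1a}
\bigl\|u^\e-\bigl(0,\theta(t,x_1/\e,y)\bigr)\bigr\|_{L^\infty(\R^+;L^2)}
+\bigl\|w^\e-v_2(t,x_1/\e,y)\bigr\|_{L^1(\R^+;L^2)}\to0.
\end{equation}
Consequently $u^\e\rightharpoonup(0,\bar\theta)$ and $w^\e\rightharpoonup0$, where
\begin{equation}\label{T1b}
\p_t\bar\theta-\p_y^2\bar\theta=-\p_y\overline{v_2\theta}.
\end{equation}
If $\Theta\not\equiv0$ and $v_0$ is not a parallel flow, this limit is not a
solution of \eqref{HNS}, in the sense of distributions, on any time interval.
\end{thm}

The second result shows how large the error can be.

\begin{thm}\label{T2}
Let $\Theta_*=\int_0^1\Theta\,dy$. There are admissible data such that, for every $t_0>0$,
\[
(u^\e,\e w^\e)\to\bigl((0,e^{t\p_y^2}\Theta_*),0\bigr)\qquad\text{in }L^\infty([t_0,\infty);L^2).
\]
In particular, if $\Theta_*=0$, the solutions converge strongly to zero at every
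positive time: all the energy is dissipated in a time which tends to zero.
\end{thm}

\begin{rmk}
No size or shape condition is imposed on $\Theta$. For instance, it may be an
arbitrarily small multiple of $\sin2\pi y$ or of the concave profile $y(1-y)$.
The perturbation in \eqref{adm} is a parallel flow in the $x_1$ direction plus a
remainder which is $O(\e^\infty)$ in $C^\infty$. For the solutions \eqref{lift}
used below, the exponent in \eqref{adm} cannot be improved: by \eqref{stab}, a
perturbation of size $o(\e)$ leaves the hydrostatic limit intact.
\end{rmk}

The third result is planar. Here $x\in\T$, $u^\e$ is scalar, and \eqref{BC} is
replaced by the stress-free condition $\p_yu^\e=w^\e=0$.

\begin{thm}\label{T3}
Let $\delta>0$, $u_0=\delta\cos2\pi y$ and $\e=\pi/j$ with $j\in\N$. Let
$\gamma_j>0$ satisfy $\gamma_j\to0$ and $\log\gamma_j=o(j)$, and take
\[
u_0^\e=u_0+\gamma_j\sin(jx)\cos(\pi y),\qquad
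w_0^\e=-\frac{j\gamma_j}{\pi}\cos(jx)\sin(\pi y).
\]
There are $c,t_*>0$ such that, for every $t\in(0,t_*]$,
\[
\liminf_{j\to\infty}\ \min\bigl(\|u^\e(t)-\overline{u^\e}(t)\|_{L^2},\ \|\e w^\e(t)\|_{L^2}\bigr)\ge ct.
\]
No weak limit point of $u^\e$ solves \eqref{HNS} with datum $u_0$.
\end{thm}

\begin{rmk}
With $\gamma_j=e^{-j/\log j}$, the data converge in every Gevrey class of index
greater than one. Thus, with stress-free walls, the classical system has no
counterpart of the Gevrey $2$ convergence theorem of \cite{PZ}, whatever Gevrey
index is chosen. As in the instability results quoted above, our data depend on
$\e$. We do not treat a single $\e$-independent datum, nor the planar problem
with no-slip walls.
\end{rmk}

Rolls of width $\e$ would be easy to insert in the data, but the data would then
not converge in $C^1$. The point is to create them from smooth perturbations. We
use a rapidly oscillating parallel flow as an amplifier which switches itself
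off. While its Reynolds number is large, it magnifies a tiny seed by an
arbitrary power of its frequency. Viscosity then removes both the flow and the
wave, and only the impulse of their Reynolds stress is left. This impulse can be
prescribed, and the process can be iterated.

Several ingredients are borrowed. The action of rolls on a shear flow is the
lift-up effect \cite{EP}, and flows independent of one variable were used by
DiPerna and Majda \cite{DM} to produce weak limits which do not solve the Euler
equations. The transfer from high to low frequencies appears in
\cite{BP,CP,CDP}, and the amplification of fine seeds by a coarser flow in
\cite{CMZ}. The use of high order approximate solutions follows \cite{G00}. The
difference of enstrophy and energy is Arnold's functional; see \cite{CFKM} for
its viscous monotonicity and \cite{LZ} for the general form of the splitting in
Appendix \ref{AppA}.

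The paper is organized as follows. Section \ref{S2} contains the generation of
rolls and the proof of Theorem \ref{T1}. In Section \ref{S3} we choose rolls
which mix the whole layer and prove Theorem \ref{T2}. Section \ref{S4} proves
Theorem \ref{T3}. The facts about Kolmogorov flows that we need are established
in Appendices \ref{AppA} and \ref{AppB}.

We close the introduction with some notation. We write $\|\cdot\|$ and
$(\cdot|\cdot)$ for the $L^2$ norm and inner product with respect to normalized
Lebesgue measure, and $\|\cdot\|_s$ for the $H^s$ norm. In the plane,
$\na^\perp=(-\p_2,\p_1)$ and $\{f,g\}=\na^\perp f\cdot\na g$. The space
$L^2_\sigma$ is the closure of the divergence-free fields in $C_c^\infty(\cS)$,
$\PP$ is the orthogonal projection onto it, and $\cA=-\PP\Delta$ is the Stokes
operator. We set $\cX=L^1(\R^+;L^2(\cS))$. By the energy estimate for the
difference of two solutions, $\cN:L^2_\sigma\to\cX$ is continuous. The constants
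$c,C>0$ may change from line to line.

\section{Generation of rolls}\label{S2}

In this section we prove Theorem \ref{T1}. Let $v=\cN(b)$ have pressure $\varpi$,
and let $1/\e\in\N$. Then
\begin{equation}\label{lift}
(u_1^\e,u_2^\e,w^\e,p^\e)(t,x,y)=(\e v_1,\theta[v],v_2,\e^2\varpi)(t,x_1/\e,y)
\end{equation}
solves \eqref{ANS}--\eqref{BC}.

We shall use the following stability estimate. The maximum principle gives
$|\theta[v]|\le\|\Theta\|_{L^\infty}$. Since $v\in L^4(\R^+\times\cS)$ and
$\frac d{dt}\|\na\theta\|^2\le C\|v\|_{L^4}^4\|\na\theta\|^2$, we also have
$\na\theta[v]\in L^\infty(\R^+;L^2)$. For another solution $v'$, the difference
$d=\theta[v']-\theta[v]$ satisfies
$\frac12\frac d{dt}\|d\|^2\le\|d\|_{L^\infty}\|v'-v\|\,\|\na\theta[v]\|$. Hence
\begin{equation}\label{stab}
\|\theta[v']-\theta[v]\|_{L^\infty(\R^+;L^2)}^2\le C(v,\Theta)\,\|v'-v\|_{\cX}.
\end{equation}

We say that $b$ is \emph{of order $m$} if $b=S(y)e_1+\varsigma$, where
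$S\in C_c^\infty(0,1)$, the field $\varsigma\in C_c^\infty(\cS)$ is divergence free, and
\[
\|S\|_{C^m}\le\e^{-1/m},\qquad \|\varsigma\|_{C^m}\le\e^{2m}
\qquad\text{for some }\e\le1/m\text{ with }1/\e\in\N.
\]
The data of \eqref{lift} then differ from $(u_0,0)$ by at most
$\e^{1-1/m}+\e^m$ in $C^m$. So a sequence of data of orders $m\to\infty$ produces
admissible data. Moreover, along such a sequence,
\begin{equation}\label{cross}
\|(u_1^\e,\e w^\e)\|_{L^\infty(\R^+;L^2)}\le\e\|b\|\to0.
\end{equation}

\begin{prop}\label{P1}
For all $m\ge1$ and $v_0\in L^2_\sigma$, the solution $\cN(v_0)$ is a limit in
$\cX$ of solutions whose data are of order $m$.
\end{prop}

The proof iterates the next statement, in which $\Gamma f=\PP(\p_xf\,e_1)$.

\begin{prop}\label{P2}
There is $f_*>0$ with the following property. Let
$b\in L^2_\sigma\cap C^\infty(\overline\cS)$, let $f\in C_c^\infty(\cS)$ satisfy
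$\|f\|_{L^\infty}\le f_*$, and let $m,N\ge1$. For large $n\in4\N$ there are
$S_n\in C_c^\infty(0,1)$ and divergence-free $\varsigma_n\in C_c^\infty(\cS)$ such that
\[
\|S_n\|_{C^m}\le Cn^{m+1}\log n,\qquad \|\varsigma_n\|_{C^m}\le n^{-N},
\]
and $\cN(b+S_ne_1+\varsigma_n)\to\cN(b+\Gamma f)$ in $\cX$.
\end{prop}

We first draw the consequences of Proposition \ref{P2}.

\begin{proof}[Proof of Proposition \ref{P1}]
Let $\mathcal G$ be the set of $v_0$ for which the conclusion holds. If
$v_0^n\in\mathcal G$ and $\cN(v_0^n)\to\cN(v_0)$ in $\cX$, then
$v_0\in\mathcal G$. In particular $\mathcal G$ is closed in $L^2_\sigma$.

Every divergence-free $\varsigma\in C_c^\infty(\cS)$ can be written as
\begin{equation}\label{dec}
\varsigma=\bar\varsigma_1(y)e_1+\Gamma f_\varsigma,\qquad
f_\varsigma=-\int_0^y\p_x^{-1}\curl(\varsigma-\bar\varsigma)\,dy',\qquad
\|f_\varsigma\|_{L^\infty}\le C\|\varsigma\|_{C^1}.
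\end{equation}
Indeed, both sides belong to $L^2_\sigma$ and have the same curl and the same
horizontal average. It therefore suffices to prove, for every $j\ge2$,
\[
(\mathrm H_j)\qquad Se_1+\Gamma f\in\mathcal G\quad\text{if }S\in C_c^\infty(0,1),\
f\in C^\infty(\overline\cS),\ \|f\|_{L^\infty}\le jf_*/2.
\]
Cutting $f$ off near the walls by a function of $y$ changes $\Gamma f$
arbitrarily little in $L^2$. So in proving $(\mathrm H_j)$ we may assume
$f\in C_c^\infty(\cS)$.

For $j=2$, apply Proposition \ref{P2} with $b=Se_1$ and $N=2m^2(m+2)$. For large
$n$, the datum $(S+S_n)e_1+\varsigma_n$ is of order $m$, with $\e=n^{-m(m+2)}$.

Assume $(\mathrm H_j)$ and let $\|f\|_{L^\infty}\le(j+1)f_*/2$. Put
$f'=\frac{j-1}{j+1}f$, and apply Proposition \ref{P2} to $b=Se_1+\Gamma f'$ and
$f-f'$. By \eqref{dec}, the datum $b+S_ne_1+\varsigma_n$ is a compactly supported
parallel flow plus $\Gamma(f'+f_{\varsigma_n})$. For large $n$ we have
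$\|f'+f_{\varsigma_n}\|_{L^\infty}\le jf_*/2$, so this datum lies in
$\mathcal G$. Letting $n\to\infty$ gives $(\mathrm H_{j+1})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Choose $b_m$ of order $m$ with $\cN(b_m)\to v$ in $\cX$. Then \eqref{T1a} follows
from \eqref{lift}, \eqref{stab} and \eqref{cross}. We have $\bar v_2=0$, and
\eqref{T1b} is the average of \eqref{scalar}.

Suppose that $\Theta\not\equiv0$ and that the limit solves \eqref{HNS} on some
time interval. Averaging \eqref{HNS} in $x$ and using the boundary condition, we
find $\overline{v_2\theta}=0$ on that interval. Now $(v_1,\theta,v_2)$ is a strong
solution of the three-dimensional Navier--Stokes equations for $t>0$, so it is
analytic in time with values in $H^2$ (see \cite[Chapter 12]{CF}). Hence
$\overline{v_2\theta}=0$ for all $t>0$. The fluctuation
$\theta'=\theta-\bar\theta$ vanishes initially and satisfies
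\[
\tfrac12\tfrac d{dt}\|\theta'\|^2+\|\na\theta'\|^2=-(\overline{v_2\theta}\,|\,\p_y\bar\theta)=0.
\]
Thus $\theta=e^{t\p_y^2}\Theta$, and \eqref{scalar} gives $v_2\p_y\theta=0$. For
$t>0$, the function $\p_y\theta$ is analytic in $y$ and not identically zero.
Therefore $v_2=0$, and $v_0$ is a parallel flow.
\end{proof}

We now describe the amplifier. Let
$Z=(X,Y)\in\T_*=(\R/\frac{8\pi}3\Z)\times\T$. For a function $G$ on $\T_*$, let
$\langle G\rangle$ be its mean, $G^\flat$ its average in $X$, and
$G^\sharp=G-G^\flat$. With the number $\lambda>0$ given by Lemma \ref{LA} in case (P), set
\[
R(\tau)=e^{-\tau},\qquad g(\tau)=e^{-\lambda R(\tau)}.
\]
The following two lemmas are proved in Appendix \ref{AppB}.

\begin{lem}\label{L1}
There is a smooth family $V^\mu=R\sin Y\,e_1+\wt V^\mu$, $\mu\in[-1,1]$, of mean
zero solutions of the Navier--Stokes equations with unit viscosity on
$\R_\tau\times\T_*$, with $\wt V^0=0$, such that for all $j,s$
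\begin{equation}\label{anc}
\|\p_\mu^j\wt V^\mu(\tau)\|_s\le
\begin{cases}CR^Cg,&\tau\le0,\\ Ce^{-\tau/2},&\tau\ge0,\end{cases}
\qquad C=C(j,s).
\end{equation}
Moreover $\langle V_1^\mu V_2^\mu\rangle=0$, and the smooth function
\[
\kappa(\mu)=\int_\R\Bigl(\bigl\langle(V_1^\mu)^2-(V_2^\mu)^2\bigr\rangle-\tfrac12R^2\Bigr)d\tau
\]
is not constant.
\end{lem}

For $T\ge1$ we introduce the weighted norms
\[
[G]_s=\sup_{\tau\ge-T}e^{\max(\tau,0)/2}\bigl(\|G^\flat(\tau)\|_s+g(\tau)^{-1}\|G^\sharp(\tau)\|_s\bigr).
\]

\begin{lem}\label{L2}
Let $|\mu|\le1$, $s\ge1$ and $\langle h\rangle=0$. The solution of
\[
\p_\tau\om+V^\mu\cdot\na\om+\na^\perp\Delta^{-1}\om\cdot\na\curl V^\mu=\Delta\om+h,
\qquad \om(-T)=0,
\]
satisfies $[\om]_s\le C_se^{C_sT}[h]_s$.
\end{lem}

\begin{proof}[Proof of Proposition \ref{P2}]
Fix $\mu_*\in(-1,1)$ with $\kappa'(\mu_*)\ne0$. Choose $f_*$ so small that the
local inverse $\kappa^{-1}$ is smooth on
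$[\kappa(\mu_*)-f_*,\kappa(\mu_*)+f_*]$, with values in $(-1,1)$.

Write $z=(x,y)$. Take $\chi_1,\chi\in C_c^\infty(0,1)$ such that
$0\le\chi_1\le1$, $\chi_1(y)=1$ on $\supp f$, and $\chi=1$ near $\supp\chi_1$. Put
$K=\T\times\supp\chi$, $K_1=\T\times\supp\chi_1$, and
\[
\mu(z)=\chi_1(y)\,\kappa^{-1}\bigl(\kappa(\mu_*)-f(z)\bigr),
\qquad\text{so that}\quad\p_x\kappa(\mu(z))=-\p_xf.
\]
Define
\[
V(\tau,z,Z)=\chi(y)R(\tau)\sin Y\,e_1+\wt V^{\mu(z)}(\tau,Z)=\na_Z^\perp\Psi_0.
\]
For each $z$, this is a Navier--Stokes solution in $(\tau,Z)$. Let $P_0$ be its
pressure, and normalize $\langle\Psi_0\rangle=\langle P_0\rangle=0$. Finally set
\[
A=\lambda^{-1}(N+m+2)\log n,\qquad T=\log A,\qquad \tau=n^2t-T,\qquad D=\na_Z+n^{-1}\na_z.
\]
For $n\in4\N$, the substitution $Z=nz$ yields functions which are $2\pi$-periodic in $x$.

Let $\sS$ be the class of $n$-dependent functions $G(\tau,z,Z)$, $\tau\ge-T$, which
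are supported in $z\in K$, whose part $G^\sharp$ is supported in $z\in K_1$, and
which satisfy
\[
\sup_z\,[\p_z^\alpha G]_s=O(n^\delta)\qquad\text{for all }\alpha,\ s\text{ and }\delta>0.
\]
This class is an algebra. It is stable under $\p_z$, $\p_Z$,
$\langle\cdot\rangle$ and $\Delta_Z^{-1}$. It is also stable under multiplication
by functions of $(t,z)$ whose $z$-derivatives of all orders are $O(n^\delta)$ on
$\R^+\times K$ for all $\delta>0$. Since $R\le A=O(\log n)$, \eqref{anc} shows that
$\Psi_0$, $\p_\tau\Psi_0$ and $P_0$ belong to $\sS$.

\smallskip\noindent$\bullet$ \emph{The slow flow.}
Let $\Psi\in\Psi_0+n^{-1}\sS$ with $\langle\Psi\rangle=0$, and put $W=D^\perp\Psi$.
Let $U=U[\Psi]$ be the no-slip Navier--Stokes solution in $\cS$ with datum $b$ and force
\[
F=-n^2\dive_z\langle W\otimes W\rangle.
\]
The tensor $\frac12\chi^2R^2e_1\otimes e_1$ has zero divergence. Therefore
\[
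F=-n^2\dive_z\Sigma+O(n^{\delta-1})\quad\text{in }L^1(\R^+;H^s),\qquad
\Sigma=\langle V\otimes V\rangle-\tfrac12\chi^2R^2e_1\otimes e_1.
\]
By \eqref{anc}, $\|\Sigma(\tau)\|_{H^s(\cS)}\le C_se^{-|\tau|/2}$. So $F$ is bounded
in $L^1(\R^+;H^s)$ for every $s$, and it concentrates at $t=0$. The matrix
$\Sigma$ is diagonal and $\int_\R(\Sigma_{11}-\Sigma_{22})d\tau=\kappa(\mu(z))$. Hence
\[
\int_0^\infty\PP F\,dt\to-\PP\bigl(\p_x\kappa(\mu)e_1\bigr)=\Gamma f.
\]

The energy estimate bounds $U$ in $L^\infty L^2\cap L^2H^1_0$, and gives
exponential decay uniformly in $n$. By the Aubin--Lions--Simon lemma, $U$ is
relatively compact in $\cX$. Every limit point is a weak solution in the energy
class with datum $b+\Gamma f$. Uniqueness in two dimensions gives
\begin{equation}\label{slowlim}
U\to\cN(b+\Gamma f)\quad\text{in }\cX.
\end{equation}

We also need interior bounds. For $\Omega=\curl U$ and $\zeta\in C_c^\infty(0,1)$,
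Ladyzhenskaya's inequality yields
\[
\tfrac d{dt}\|\zeta\Omega\|^2+\|\na(\zeta\Omega)\|^2
\le C\|\Omega\|^2+C\|U\|_{L^4}^4\|\zeta\Omega\|^2+C\|\curl F\|\,\|\zeta\Omega\|.
\]
Thus $U$ is bounded in $L^\infty H^1_{loc}\cap L^2H^2_{loc}$. We differentiate the
vorticity equation and repeat the estimate with smaller cut-offs, using
$\|U\|^2_{L^\infty(\supp\zeta)}+\|\na U\|^2_{L^4(\supp\zeta)}\in L^1(\R^+)$ as
Gronwall weight. This bounds $U$ in $L^\infty(\R^+;H^s_{loc})$ for every $s$,
uniformly in $n$.

If $\Psi'-\Psi\in n^{-j}\sS$ with $j\ge1$, the two forces differ by
$O(n^{\delta-j})$ in $L^1L^2$. So the two flows differ by $O(n^{\delta-j})$ in
$L^\infty L^2$. Interpolating with the interior bounds, we obtain
\begin{equation}\label{slowdiff}
\|U[\Psi']-U[\Psi]\|_{L^\infty(\R^+;C^s(K))}=O(n^{\delta-j})
\qquad\text{for all }s\text{ and }\delta>0.
\end{equation}

\smallskip\noindent$\bullet$ \emph{The correctors.}
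Set
\[
v^{a}=U+\na^\perp\bigl(\Psi(\tau,z,nz)\bigr)=U+nW(\tau,z,nz),
\]
and add $n^2P(\tau,z,nz)$ to the pressure of $U$, where $\langle P\rangle=0$. Since
$D\cdot W=0$, we have $F=-n^3\langle W\cdot DW\rangle$. The residual of $v^a$ in the
unforced equations is therefore $n^3\cE(\tau,z,nz)$, with
\[
\cE=(\p_\tau-D^2)W+DP+W\cdot DW-\langle W\cdot DW\rangle
+n^{-1}U\cdot DW+n^{-2}W\cdot\na_zU.
\]
Note that $\langle\cE\rangle=0$. For $(\Psi,P)=(\Psi_0,P_0)$ we have $\cE\in n^{-1}\sS$.

Suppose that $\cE=n^{-j}\rho$ with $\rho\in\sS$ and $j\ge1$. For each $z$, solve on $\T_*$
\begin{equation}\label{corr}
(\p_\tau-\Delta_Z)V'+V\cdot\na_ZV'+V'\cdot\na_ZV+\na_ZP'=-\rho,\qquad
V'=\na_Z^\perp\Psi',\qquad V'|_{\tau=-T}=0,
\end{equation}
with $\langle\Psi'\rangle=\langle P'\rangle=0$. For $z\in K_1$ we have
$V=V^{\mu(z)}$. For $z\notin K_1$, the source does not depend on $X$, so $V'$ is a
parallel flow and the terms containing $V$ vanish. We may thus replace $V$ by
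$V^{\mu(z)}$ in \eqref{corr} for all $z$.

Apply Lemma \ref{L2} to the curl of \eqref{corr}, and then successively to its
$z$-derivatives. The commutators contain only derivatives of
$\wt V^{\mu(z)}\in\sS$, and $e^{C_sT}=O(n^\delta)$. Hence $\Psi'\in\sS$. The
equation then gives $P',\p_\tau\Psi'\in\sS$.

Replace $(\Psi,P)$ by $(\Psi+n^{-j}\Psi',P+n^{-j}P')$ and update $U$. The terms of
order $n^{-j}$ in $\cE$ cancel by \eqref{corr}. All other changes lie in
$n^{-j-1}\sS$; for those caused by $U$, use \eqref{slowdiff}. By induction we reach
$\cE\in n^{-J}\sS$ for any prescribed $J$.

\smallskip\noindent$\bullet$ \emph{The initial data.}
The correctors vanish at $t=0$. Thus $v^a(0)=b+S_ne_1+\varsigma_n$, where
\[
S_n=-A\,\p_y\bigl(\chi(y)\cos ny\bigr),
\]
and $\varsigma_n$ is the perpendicular gradient of the stream function of
$\wt V^{\mu(z)}$ evaluated at $(\tau,Z)=(-T,nz)$. The bound on $S_n$ is clear. By
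\eqref{anc}, for large $n$,
\[
\|\varsigma_n\|_{C^m}\le Cn^{m+1}A^Ce^{-\lambda A}\le n^{-N}.
\]

\smallskip\noindent$\bullet$ \emph{The error estimate.}
Let $d=\cN(v^a(0))-v^a$. Then $d(0)=0$ and
\[
\tfrac12\tfrac d{dt}\|d\|^2+\|\na d\|^2
\le n^2\|DW\|_{L^\infty}\|d\|^2+C\|\na U\|\,\|d\|\,\|\na d\|+n^3\|\cE\|_{L^\infty}\|d\|.
\]
We have $n^2\int_0^\infty\|DW\|_{L^\infty}dt\le C_0A+o(1)$, with $C_0$ independent
of $J$. The inequalities of Gronwall and Poincar\'e give
$e^t\|d(t)\|\le C_Je^{C_0A}n^{2-J}$. Since $A$ is a fixed multiple of $\log n$, a
large $J$ ensures that $d\to0$ in $\cX$. Finally
$\|nW(\tau,z,nz)\|_\cX=O(n^{\delta-1})$, and \eqref{slowlim} completes the proof.
\end{proof}

\section{Complete mixing of the layer}\label{S3}

In this section we prove Theorem \ref{T2}. We use tall and narrow rolls. Their
Reynolds number is large, so their stability has to be proved.

\begin{lem}\label{L3}
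Let $a\in C_c^\infty(0,1)$ and $T,T'>0$. For $k\in\N$ put $\tau=k^2t-T$, $X=kx$, and
\[
\psi_0=e^{-\tau}a(y)\sin X,\qquad v^0=\na^\perp\bigl(k\psi_0(\tau,kx,y)\bigr),
\qquad v=\cN(v^0|_{t=0}).
\]
Then $\|v(t)\|\le C_ak^2e^{-\tau}$ for all $t\ge0$. For large $k$, we also have
$\|v(t)-v^0(t)\|\le C_{a,T,T'}$ whenever $\tau\le T'$.
\end{lem}

We postpone the proof of the lemma to the end of the section.

\begin{proof}[Proof of Theorem \ref{T2}]
Fix $\varphi_1,\dots,\varphi_l\in C_c^\infty(0,1)$. Let $a\ge0$ be positive exactly
on an open interval $I$ which contains their supports. In the variables
$(\tau,X,y)$, solve backward
\[
\p_\tau\phi_i+\{\psi_0,\phi_i\}+\p_X^2\phi_i=0,\qquad \phi_i(T')=\varphi_i(y).
\]
The solutions are smooth, supported in $y\in\overline I$, and independent of $k$ and $T$.

Let $\theta=\theta[v]$, with $v$ as in Lemma \ref{L3}. We test \eqref{scalar} with
$\phi_i(\tau,kx,y)$ up to $\tau=T'$, and with $\varphi_i$ from then until $t=1/k$.
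Since $\theta$ is bounded, the two estimates of Lemma \ref{L3} give
\begin{equation}\label{dual}
\limsup_{k\to\infty}\bigl|(\theta(1/k)|\varphi_i)-(\Theta|\phi_i(-T))\bigr|\le Ce^{-T'},
\end{equation}
where $C$ does not depend on $T$ or $T'$.

In the time variable $\sigma=e^{-\tau}$,
\[
\p_\sigma\phi_i=\{a\sin X,\phi_i\}+\sigma^{-1}\p_X^2\phi_i,\qquad
\int_1^\infty\sigma^{-1}\|\p_X\phi_i\|^2d\sigma<\infty.
\]
Because the harmonic series diverges, there are $\sigma_j\to\infty$ such that
\[
\sum_{i\le l}\int_{\sigma_j}^{\sigma_j+1}\|\p_X\phi_i\|^2d\sigma\to0.
\]
Along a subsequence, $\phi_i(\sigma_j+\cdot)$ converges in
$C([0,1];L^2_{weak})$. The limit $\phi$ does not depend on $X$ and solves
$\p_\sigma\phi=a\cos X\,\p_y\phi$. Hence it is constant on $I$. It vanishes outside
$I$ and has the same integral as $\varphi_i$. With $T_j=\log\sigma_j$, we conclude that
\begin{equation}\label{avg}
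(\Theta|\phi_i(-T_j))\to\frac1{|I|}\int_I\Theta\,dy\int_0^1\varphi_i\,dy.
\end{equation}

Now take $\varphi_1,\varphi_2,\dots$ dense in $L^2(0,1)$. For each $l$, choose
successively $I$ close to $(0,1)$, $T'$ large, $T$ large as in \eqref{avg}, and
$k=k_l\ge l$ large. The resulting $\theta^l=\theta[v^l]$ are uniformly bounded and
$2\pi/k_l$-periodic in $x$. With $t_l=1/k_l$, we deduce from \eqref{dual},
\eqref{avg} and Lemma \ref{L3} that
\[
\theta^l(t_l)\rightharpoonup\Theta_*\quad\text{in }L^2(\cS),\qquad
\sup_{t\ge t_l}\|v^l(t)\|\to0.
\]
Duhamel's formula gives
\[
\bigl\|\theta^l(t)-e^{(t-t_l)\Delta}\theta^l(t_l)\bigr\|
\le C\|\Theta\|_{L^\infty}\sup_{t'\ge t_l}\|v^l(t')\|.
\]
Since the heat semigroup is compact, $\theta^l\to e^{t\p_y^2}\Theta_*$ in
$L^\infty([t_0,\infty);L^2)$ for all $t_0>0$.

By Proposition \ref{P1} and \eqref{stab}, there is $b_l$ of order $l$ with
$\|\theta[\cN(b_l)]-\theta^l\|_{L^\infty L^2}\le1/l$. The theorem follows from
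\eqref{lift} and \eqref{cross}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L3}]
The stream function of $v$ stays odd and $2\pi/k$-periodic in $x$. On this class
$\cA\ge k^2$, which gives the first estimate. From now on $\tau\le T'$, and the
constants may depend on $a$, $T$ and $T'$.

\smallskip\noindent$\bullet$ \emph{An approximate solution.}
Put $\Delta_k=\p_X^2+k^{-2}\p_y^2$. The vorticity equation for a stream function
$k\psi(\tau,kx,y)$ is $k^5$ times
\[
(\p_\tau-\Delta_k)\Delta_k\psi+\{\psi,(\Delta_k+1)\psi\}=0.
\]
We insert $\psi=\sum_{j=0}^3k^{-2j}\psi_j$. The equation of order zero holds, and
$(\p_X^2+1)\psi_0=0$. For $j\ge1$ we must solve
\[
(\p_\tau-\p_X^2)\p_X^2\psi_j+\{\psi_0,(\p_X^2+1)\psi_j\}=f_j,\qquad \psi_j(-T)=0.
\]
Here $f_j$ is determined by $\psi_0,\dots,\psi_{j-1}$. It is smooth, odd in $X$,
and supported in $y\in\supp a$.

Let $\Pi$ be the projection onto the modes $\sin lX$ with $l\ge2$, and let $M$ be
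the multiplier $l^2/(l^2-1)$ on these modes. Then $\rho=(\p_X^2+1)\psi_j$ must satisfy
\[
M(\p_\tau-\p_X^2)\rho+\Pi\{\psi_0,\rho\}=\Pi f_j.
\]
We have $1\le M\le4/3$, the operators $M$ and $\Pi$ commute with derivatives, and
the transport term is skew. The usual $H^s$ energy estimates therefore give a
smooth solution. It vanishes for $y\notin\supp a$, where the equation is a
homogeneous heat equation. The coefficient of $\sin X$ in $\psi_j$ is then found
from an ordinary differential equation in $\tau$.

Let $\Psi^a=k\psi(\tau,kx,y)$ and $v^a=\na^\perp\Psi^a$. Then $\|v^a-v^0\|\le C$.
The residual in the vorticity equation is $O(k^{-3})$ and odd in $x$. Integrating
it in $x$, we see that $v^a$ solves the Navier--Stokes equations with a residual
$r$ satisfying $\|r\|\le Ck^{-4}$. Both $\Psi^a$ and $q^a=(\Delta+k^2)\Psi^a$ are
$k$ times a function of $(\tau,X,y)$ with bounded derivatives.

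\smallskip\noindent$\bullet$ \emph{Stability.}
Write $d=v-v^a=\na^\perp\phi$, with $\phi$ odd in $x$, and $q=(\Delta+k^2)\phi$. Set
\[
H=\|\na d\|^2-k^2\|d\|^2,\qquad \cF=H+\|d\|^2,\qquad \cD=\|\cA d\|^2-k^2\|\na d\|^2.
\]
Since $\|\p_x\phi\|\ge k\|\phi\|$ and $\cA\ge k^2$, we have
\begin{gather*}
H=\|q\|^2+k^2\bigl(\|\na\phi\|^2-k^2\|\phi\|^2\bigr)\ge\|q\|^2+k^2\|\p_y\phi\|^2,\\
\|(\cA-k^2)d\|^2\le\cD,\qquad \|(\cA-k^2)d\|^2\le\|\cA d\|^2\le\cD+k^4\cF.
\end{gather*}
We test the equation of $d$ with $d+(\cA-k^2)d$. Note that
$(\cA-k^2)d=-\na^\perp q+\na p_S$, where the Stokes pressure $p_S$ is harmonic and
$\|\na p_S\|\le C\|\cA d\|$.

The linear term $G=v^a\cdot\na d+d\cdot\na v^a$ is supported in $y\in\supp a$, and
$\curl G=\{\Psi^a,q\}+\{\phi,q^a\}$. Integration by parts gives
\begin{align*}
|(G|\na^\perp q)|+|(G|d)|&=|(\{\phi,q^a\}|q)|+|(\{\Psi^a,\phi\}|q)|\\
&\le C\bigl(k\|\p_x\phi\|+k^2\|\p_y\phi\|\bigr)\|q\|\le Ck\cF.
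\end{align*}
The field $\na p_S$ is $2\pi/k$-periodic and has zero horizontal average. Its
nonzero Fourier modes are combinations of $e^{-|\xi|y}$ and $e^{-|\xi|(1-y)}$ with
$|\xi|\ge k$. Hence its $L^2$ norm on the support of $G$ is at most
$Ce^{-ck}\|\cA d\|$, and
\[
|(G|\na p_S)|\le Ck^3e^{-ck}\|\cA d\|^2.
\]
Finally, Ladyzhenskaya's inequality and $\|\na d\|^2\le\|d\|\,\|\cA d\|$ give
$\|d\cdot\na d\|\le C\|d\|\,\|\cA d\|$. Altogether,
\[
\tfrac12\cF'+\cD\le Ck\cF+C\bigl(k^3e^{-ck}+\sqrt\cF\bigr)(\cD+k^4\cF)
+\|r\|\bigl(\sqrt\cD+\sqrt\cF\bigr).
\]
As long as $\cF\le k^{-4}$, this implies $\cF'\le Ck^2\cF+Ck^{-8}$. The time
interval has length $(T+T')k^{-2}$ and $\cF(0)=0$. So $\cF\le Ck^{-10}$, which
closes the bootstrap and proves the lemma.
\end{proof}

\section{The planar problem with stress-free walls}\label{S4}

Here we cannot follow the solution beyond the first instability. We show instead
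that it can never settle back on the laminar flow.

\begin{proof}[Proof of Theorem \ref{T3}]
Set $(u^\e,\e w^\e)=\delta v(s,X,Y)$, with $s=4\pi^2t$, $X=2jx$ and $Y=2\pi y$. Then
\[
\p_sv+\cR\,v\cdot\na v+\na\varpi=\Delta v,\qquad \cR=\frac{\delta}{2\pi\e},
\]
in $(\R/4\pi\Z)\times(0,2\pi)$, with stress-free walls. The solution is global and
has zero mean. Its vorticity keeps the symmetry
$\curl v(X+2\pi,2\pi-Y)=-\curl v(X,Y)$. So it contains only the modes
$e^{ikX/2}\sin(lY/2)$ with $k+l$ even.

Decompose orthogonally $v=a(s)\cos Y\,e_1+\wt v$, and let $\om=\curl\wt v$. Then
$a(0)=1$, and the enstrophy inequality gives $|a|+\|\om\|\le C$. We use case (W)
of Lemma \ref{LA}, extend $\pi_\pm$ by zero to the modes with $k=0$, and put
$z_\pm=\|\pi_\pm\om\|$. Let
\[
h=\|\wt v\|^2-\|\om\|^2,\qquad D=\|(\Delta+1)\wt v\|^2,\qquad I(s)=\int_0^sD.
\]
No mode of $\wt v$ has wave number one, so $D\ge c\|\om\|^2$. The energy and
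enstrophy identities read
\begin{equation}\label{EZ}
\tfrac d{ds}\|v\|^2=-2\|v\|^2+2h,\qquad h'=-2h+2D.
\end{equation}

We work on $0\le s\le1/4$. The initial perturbation has wave vectors
$(\pm\frac12,\frac12)$, so $h(0)>0$. Hence $h>0$ and $h\ge I$. The form $-h$ is
coercive on the modes of $\om$ with $k=0$. Therefore \eqref{split} gives
\begin{equation}\label{cone}
I\le h\le Cz_+z_-,\qquad \|\om\|\le C(z_++z_-).
\end{equation}
By \eqref{EZ}, $\|v(s)\|^2\ge e^{-2s}\|v(0)\|^2$, and so
\begin{equation}\label{alow}
a^2\ge e^{-2s}-C\|\om\|^2.
\end{equation}
The projections $\pi_\pm$ have smooth kernels. Projecting the vorticity equation
and using \eqref{rate}, we obtain, almost everywhere,
\begin{equation}\label{zpm}
|z_\pm'\mp\lambda\cR az_\pm|\le C\cR\|\om\|^2+C\|\om\|,\qquad |a'|\le C\cR\|\om\|^2+C.
\end{equation}

\smallskip\noindent$\bullet$ \emph{The first instability.}
Since $\om(0)$ is odd in $X$, we have $z_+(0)=z_-(0)\simeq\gamma_j$. Fix a small
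$\eta>0$ and let $j$ be large. While $z_+\le\eta$ and $z_-\le2z_+$, the relations
\eqref{cone}--\eqref{zpm} give
\[
a\ge\tfrac12,\qquad \tfrac\lambda4\cR z_+\le z_+'\le C\cR z_+,
\]
and $z_-'<0$ whenever $z_-\ge z_+$. Thus $z_-\le2z_+$ persists, and $z_+$ reaches
$\eta$ at a time
\[
s_j\le C\cR^{-1}\log(1/\gamma_j)\to0.
\]
The upper bound on $z_+'$ shows that $I(s_j)\ge c\int_0^{s_j}z_+^2\ge c/\cR$.

\smallskip\noindent$\bullet$ \emph{The departure.}
By \eqref{alow}, \eqref{zpm} and the boundedness of $a$ and $z_\pm$,
\[
\tfrac d{ds}\bigl(a(z_+-z_-)\bigr)\ge c\cR(z_++z_-)-C\cR D-C.
\]
We integrate and use \eqref{cone}. For $s\ge s_j$,
\[
\int_0^s\sqrt I\le C\int_0^s(z_++z_-)\le CI(s)+C\cR^{-1}\le CI(s).
\]
So the positive function $L(s)=\int_0^s\sqrt I$ satisfies $L'\ge c\sqrt L$ for
$s\ge s_j$. Hence
\begin{equation}\label{depart}
h(s)\ge I(s)\ge cL(s)\ge c(s-s_j)^2.
\end{equation}

Only the part $v^{\rm low}$ of $v$ with wave vectors $(\pm\frac12,\frac12)$
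contributes positively to $h$. Thus $\|v^{\rm low}\|^2\ge2h$. The two components
of $v^{\rm low}$ have equal norms and zero horizontal average, so \eqref{depart}
proves the lower bound in the theorem.

Since $e^{2s}h$ is increasing and $\|\wt v\|^2\ge2h$, \eqref{EZ} also gives
\[
\tfrac12a^2=\|v\|^2-\|\wt v\|^2\le e^{-2s}\|v(0)\|^2+2sh-2h.
\]
Consequently $\limsup_ja(s)^2\le e^{-2s}-cs^2$. A weak limit point of $u^\e$ does
not depend on $x$. If it solved \eqref{HNS} with datum $u_0$, it would solve the
heat equation, and its coefficient $a$ would be $e^{-s}$. This contradicts the
last inequality.
\end{proof}

\appendix
\section{The linearized Euler operator at a Kolmogorov flow}\label{AppA}

We treat two spaces $\mathcal H$ of real $L^2$ vorticities at the same time.
\begin{itemize}
\item[(P)] The domain is $\T_*$, and $\mathcal H$ consists of the functions with
$\om^\flat=0$. The profile is $\beta=\sin Y$, and $k_0=3/4$.
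\item[(W)] The domain is $(\R/4\pi\Z)\times(0,2\pi)$, and $\mathcal H$ is spanned by
the modes $e^{ikX/2}\sin(lY/2)$ with $k\ne0$ and $k+l$ even. The profile is
$\beta=\cos Y$, and $k_0=1/2$.
\end{itemize}
The linearized Euler operator at $\beta e_1$ is $\cJ B$, where
$\cJ=-\beta\p_X$ is skew and $B=1+\Delta^{-1}$ is symmetric. Let
$H(\om,\om')=(B\om|\om')$ and $H(\om)=H(\om,\om)$. In both cases $B$ is invertible
on $\mathcal H$ and has a negative subspace of dimension two. Moreover, $\cJ B$ is
skew for $H$.

We use the classical fact that $\cJ B$ has an eigenfunction $e^{ik_0X}\phi(Y)$
whose eigenvalue has real part $\lambda>0$. In case (P) this holds for every wave
number in $(0,1)$; see \cite{FSV,BFY}. In case (W) we use the theorem of Lin
\cite{Lin}: if $-\beta''/\beta$ is bounded and positive, and the lowest Dirichlet
eigenvalue of $-\p_Y^2+\beta''/\beta$ is $-k_*^2<0$, then every wave number in
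$(0,k_*)$ is unstable. Here $k_*^2=3/4$.

Rayleigh's equation shows that $\phi$ is smooth. The form $H$ vanishes on unstable
modes. On the other hand, for the wave number $k_0$ it is positive definite on
the functions which are odd about $Y=\pi/2$ in case (P), and about $Y=\pi$ in
case (W). So $\phi$ is even about that point. In particular, in case (W) the
eigenfunction belongs to the complexification of $\mathcal H$.

\begin{lem}\label{LA}
There are complementary projections $\pi_+,\pi_-,\pi_c$ on $\mathcal H$, commuting
with $\cJ B$, such that $\pi_\pm$ have rank two and smooth kernels, and
\begin{gather}
(\pi_\pm\cJ B\om|\pi_\pm\om)=\pm\lambda\|\pi_\pm\om\|^2,\label{rate}\\
H(\om)=H(\pi_c\om)+2H(\pi_+\om,\pi_-\om),\qquad H(\pi_c\om)\ge c\|\pi_c\om\|^2.\label{split}
\end{gather}
If $\om$ is odd in $X$, then $\|\pi_+\om\|=\|\pi_-\om\|$.
\end{lem}

\begin{proof}
Let $E_+=\{\mathrm{Re}(\zeta e^{ik_0X}\phi):\zeta\in\mathbb C\}$. Let $E_-$ be its
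image under the reflection $X\mapsto-X$, which preserves $H$ and anticommutes with
$\cJ B$. The flow of $\cJ B$ conserves $H$, and on $E_\pm$ it multiplies norms by
$e^{\pm\lambda s}$. Hence $H$ vanishes on each of $E_\pm$.

Since the negative index of $H$ is two, $H$ cannot vanish on a subspace of
dimension three. So no nonzero vector of $E_\pm$ is $H$-orthogonal to $E_\mp$, and
$H$ has signature $(2,2)$ on $E_+\oplus E_-$. The $H$-orthogonal complement $E_c$
of this sum is invariant, and $H\ge0$ on $E_c$.

Let $\pi_\pm$ and $\pi_c$ be the associated projections. For $\om\in E_c$, the
Cauchy--Schwarz inequality on $E_c$ gives
\[
\|\om\|\le C\|B\om\|=C\sup_{\|\om'\|=1}H(\om,\pi_c\om')\le C\sqrt{H(\om)}.
\]
The kernels of $\pi_\pm$ are built from $E_\pm$ and $BE_\mp$, so they are smooth.
The reflection exchanges $\pi_+$ and $\pi_-$, which proves the last assertion.
\end{proof}

\section{The proof of Lemmas \ref{L1} and \ref{L2}}\label{AppB}

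We are in case (P). The Navier--Stokes equations linearized at $R\sin Y\,e_1$ act
as the heat equation on $\om^\flat$. On $\mathcal H$ they read
\begin{equation}\label{lin}
\p_\tau\om=\Delta\om+R\cJ B\om+h.
\end{equation}
Let
\[
Q_+=\|\pi_+\om\|^2,\qquad Q_0=H(\pi_c\om)+\|\pi_-\om\|^2,\qquad Q=Q_++Q_0\simeq\|\om\|^2.
\]
The forms $Q_+$ and $Q_0-H$ have finite rank and smooth kernels, and
$H(\om,\Delta\om)\le\|\om\|^2$. So Lemma \ref{LA} gives
\begin{equation}\label{Qs}
|Q_+'-2\lambda RQ_+|\le CQ+C\|h\|^2,\qquad Q_0'\le CQ+C\|h\|^2.
\end{equation}
For $\tau\le0$ and $s\ge1$, the $H^s$ energy estimate and interpolation give
\begin{equation}\label{Hs}
\begin{aligned}
\tfrac d{d\tau}\|\om\|_s^2&\le-c\|\om\|_{s+1}^2+CR^2\|\om\|_s^2+C\|h\|_{s-1}^2\\
&\le CR^{2s+2}\|\om\|^2+C\|h\|_{s-1}^2.
\end{aligned}
\end{equation}
Thus $\wt Q=Q+R^{-2s-2}\|\om\|_s^2$ satisfies
$\wt Q'\le(2\lambda R+C)\wt Q+C\|h\|_{s-1}^2$. Recall that $g'=\lambda Rg$. If
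$\om(\sigma_0)=0$, Gronwall's inequality yields
\begin{equation}\label{sharp}
\|\om(\tau)\|_s^2\le C_s\,g(\tau)^2\int_{\sigma_0}^\tau
R(\sigma)^{C_s}g(\sigma)^{-2}\|h(\sigma)\|_{s-1}^2\,d\sigma,
\qquad \sigma_0\le\tau\le0.
\end{equation}

\begin{proof}[Proof of Lemma \ref{L1}]
We first take $h=0$ in \eqref{lin}. By \eqref{Qs}, there is $\tau_0<0$ such that
the cone $Q_0\le Q_+$ is forward invariant for $\tau\le\tau_0$. In this cone
$Q_+'\ge(2\lambda R-C)Q_+$. Start at time $\sigma_0<\tau_0$ from an element of
$E_+$, scaled so that $Q_+(\tau_0)=1$. Then $\|\om\|\le CR^Cg$ on
$[\sigma_0,\tau_0]$, uniformly in $\sigma_0$. By \eqref{Hs}, a bound of the same
form holds in every $H^s$. Letting $\sigma_0\to-\infty$ along a subsequence, we
obtain a nonzero solution $\om_1$ with
\[
\|\om_1(\tau)\|_s\le C_sR^{C_s}g,\qquad \tau\le\tau_0.
\]

We look for $\curl\wt V^\mu=\mu\om_1+\rho$. The remainder $\rho$ solves the
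linearized equation from $\tau=-\infty$, with source
$-\wt V^\mu\cdot\na\curl\wt V^\mu$. In terms of the vorticity, this source is
bounded and bilinear from $H^s\times H^s$ to $H^{s-1}$.

Suppose that $\|\rho\|_s\le g^{3/2}$ and $|\mu|\le2$. The source is then
$O(R^Cg^2)$. We use \eqref{sharp} for its part in $\mathcal H$ and the heat
equation for the rest, and find that the response is also $O(R^Cg^2)$.
Differences are estimated in the same way. Hence, if $\tau_s$ is negative enough,
we have a contraction on the unit ball of the norm
$\sup_{\tau\le\tau_s}g^{-3/2}\|\rho\|_s$. The fixed point does not depend on $s$,
by uniqueness. It is holomorphic in $\mu$ for $|\mu|<2$, and Cauchy's estimates
give \eqref{anc} for $\tau\le\tau_s$.

For real $\mu$, the solution continues globally and depends smoothly on $\mu$, by
the two-dimensional theory. Since $-\Delta\ge9/16>1/2$ on mean zero functions, the
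solution is $O(e^{-\tau/2})$ in every $H^s$ as $\tau\to+\infty$. The same holds for
its $\mu$-derivatives, which solve linear equations with exponentially decaying
coefficients. This proves \eqref{anc}.

The map $\om\mapsto-\om(X+\pi/k_0,\pi-Y)$ is a symmetry of the Navier--Stokes
equations. It fixes the Kolmogorov flow and every element of $E_+$, so it fixes
$V^\mu$. It changes the sign of $\langle V_1V_2\rangle$, which must therefore vanish.

Finally let $\mathfrak h=\|V^\mu\|^2-\|\na V^\mu\|^2$. The function
$\mathfrak e=\|V^\mu\|^2-R^2/2$ tends to zero at $\pm\infty$ and satisfies
$\mathfrak e'=-2\mathfrak e+2\mathfrak h$. Hence $\int\mathfrak e=\int\mathfrak h$.
The only wave vectors of length less than one are $(\pm k_0,0)$, and the
corresponding velocities are vertical. So $\mathfrak h\le\|V_2^\mu\|^2$, and
\[
\kappa(\mu)=\int_\R\bigl(\mathfrak h-2\|V_2^\mu\|^2\bigr)d\tau\le-\int_\R\|V_2^\mu\|^2d\tau.
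\]
The right-hand side is negative for $\mu\ne0$, because $\om_1$ depends on $X$.
Since $\kappa(0)=0$, the function $\kappa$ is not constant.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L2}]
Let $\tau_s<0$ be a constant to be chosen, and suppose first that $-T<\tau_s$. Put
\[
M=\sup_{-T\le\tau\le\tau_s}g^{-1}\|\om^\sharp\|_s,\qquad
\Lambda=\wt V^\mu\cdot\na\om+\na^\perp\Delta^{-1}\om\cdot\na\curl\wt V^\mu.
\]
Two parallel flows do not interact, so $\Lambda^\flat$ involves $\om$ only through
$\om^\sharp$. By \eqref{anc},
\[
\|\Lambda^\flat\|_{s-1}\le CR^Cg^2M,\qquad \|\Lambda^\sharp\|_{s-1}\le CR^Cg\|\om\|_s.
\]
The heat equation for $\om^\flat$ then gives
$\|\om(\tau)\|_s\le Ce^T[h]_s+Cg(\tau)M$ on $[-T,\tau_s]$. Inserting this into
\eqref{sharp}, we obtain
\[
M^2\le Ce^{CT}[h]_s^2+CM^2\int_{-\infty}^{\tau_s}R^Cg^2\,d\sigma.
\]
If $\tau_s$ is negative enough, independently of $T$, the last term is absorbed.
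This proves the estimate on $[-T,\tau_s]$.

For $\tau\ge\max(\tau_s,-T)$, the weight $g$ is comparable to one, and
$\|V^\mu\|_{s+2}\le Ce^{-\tau/2}$. The $H^s$ energy estimate and
$-\Delta\ge9/16>1/2$ propagate the bound with the weight $e^{\tau/2}$.
\end{proof}

\end{document}
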